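# Discrete restriction to the sphere beyond the decoupling exponent

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $n\ge4$, let $\lambda\ge1$ be an integer, and put $N=\sqrt\lambda$. Throughout,
$$F(x)=\sum_{\xi\in\mathbb Z^n,\ |\xi|^2=\lambda}a_\xi\, e(\xi\cdot x),\qquad \|F\|_{L^2(\mathbb T^n)}=1 .$$
Bourgain [B1] conjectured that, for every $\epsilon>0$,
$$\|F\|_p\ll N^{\epsilon}\quad\text{for } p\le \tfrac{2n}{n-2}=2+\tfrac4{n-2},\tag{1}$$
$$\|F\|_p\ll N^{\frac{n-2}2-\frac np+\epsilon}\quad\text{for } p\ge 2+\tfrac4{n-2}.\tag{2}$$

**Previous results.** Bourgain proved (2) for $p\ge\frac{2(n+1)}{n-3}$. Bourgain and Demeter extended this to $p\ge \frac{2n}{n-3}$ in [BD1], and further for $n=4,5$ in [BD2]. The best known ranges come from their decoupling theorem [BD3]:
$$\text{(1) holds for }p\le 2+\tfrac4{n-1},\qquad \text{(2) holds for }p\ge 2+\tfrac4{n-3}.$$
Pezzi [P] removed the $\epsilon$ from (2) for $n\ge5$ and $p>\frac{2n}{n-4}$.

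We improve all three of these ranges. For $4\le n\le 11$ put $\kappa_n=10^{-9}$. For $n\ge12$ put
$$\kappa_n=\frac1{2k-1}\Big(k-2-\frac{2k}{n-2k+1}\Big),\qquad k=\lfloor n/4\rfloor .$$
Put $\tau_n=\kappa_n/(2-\kappa_n)$ for $n\ge5$, and $\tau_4=\kappa_4/(3-2\kappa_4)$.

**Theorem.** *Let $n\ge4$.*

*(a) Estimate (1) holds for $p\le 2+\dfrac4{n-1-\kappa_n}$.*

*(b) Estimate (2) holds for $p\ge 2+\dfrac4{n-3+\tau_n}$.*

*(c) If $n\ge5$ and $p>2+\dfrac4{n-3+\tau_n}$, then (2) holds with $\epsilon=0$.*

In this notation decoupling gives $\kappa=\tau=0$, and the conjecture is $\kappa=\tau=1$. We have $\kappa_{12}=\frac1{35}$, $\kappa_{16}=\frac{10}{63}$, and
$$\kappa_n\to\tfrac12,\qquad \tau_n\to\tfrac13\qquad(n\to\infty).$$
The value $10^{-9}$ is not optimized. The full conjecture remains open, and we prove nothing new for $n=3$.

Part (c) includes $p=4$ for all $n\ge5$. Thus every set $A$ of lattice points on the sphere has additive energy $O(N^{n-4}|A|^2)$, which is sharp for the whole sphere.

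**Method.** The eigenfunction $F$ is fixed by a convolution operator on $(s^{-1}\mathbb Z/\mathbb Z)^n$ for every $s$. Averaging over $s$ shows that a nearly extremal level set meets typical cosets of these groups sparsely. We then pair a large modulus against an average of smaller ones, and bound the former by a high moment of Kloosterman sums.

Averaging over prime moduli appears in Hu–Li [HL] and in [BD1]. The use of a high moment is modelled on Karatsuba's bound for double character sums. Section 5 uses Xu's method of deducing stratifications from moments [X]; see also [KMS]. Section 7 adapts Bourgain's truncated divisor argument [B2].

## 2. Ramanujan multipliers

Write $v=v(\xi)=|\xi|^2-\lambda$, and let $P$ be the projection onto the frequencies with $v=0$.

Let $q$ be a power of a prime $\ell\nmid2\lambda$. Let $\chi$ be the quadratic character of $\mathbb F_q$, let $\psi(y)=e(\operatorname{Tr}(y)/\ell)$, and let $c=\lambda/4\in\mathbb F_\ell^\times$. Define
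$$K_q(y)=q^{-1/2}\sum_{t\in\mathbb F_q^\times}\chi(t)^n\psi(t^{-1}+ty),$$
$$\mathcal C_q(b_1,\dots,b_{2k})=q^{-n}\sum_{u\in\mathbb F_q^n}\prod_{i=1}^{2k}K_q(c|u-b_i|^2),$$
where $|u|^2=\sum u_i^2$. The bounds of Weil and Salié give $|K_q|\le2$. Since $\overline{K_q}=\chi(-1)^nK_q$, the sum $\mathcal C_q$ is real.

Let $s$ be a product of boundedly many distinct primes not dividing $2\lambda$, and put
$$H_s=(s^{-1}\mathbb Z/\mathbb Z)^n\cong\prod_{\ell\mid s}\mathbb F_\ell^n.$$
Let $T_s$, $\Pi_s$ and $\mathrm{Av}_s$ be the operators with Fourier multipliers $t_s(v)=c_s(v)/\varphi(s)$, $1_{s\mid v}$ and $1_{s\mid\xi}$, where $c_s$ is the Ramanujan sum. All three are convolutions with measures on $H_s$, so they commute with multiplication by $H_s$-invariant functions. Also
$$PT_s=P,\qquad T_s=\prod_{\ell\mid s}T_\ell,\qquad \Pi_s=\frac1s\sum_{d\mid s}\varphi(d)T_d .\tag{3}$$
Evaluating Gauss sums gives, for some $|\varepsilon_\ell|=1$,
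$$T_\ell h(x)=\frac{\varepsilon_\ell}{(\ell-1)\ell^{(n-1)/2}}\sum_{b\in\mathbb F_\ell^n}K_\ell(c|b|^2)\,h(x-b/\ell).\tag{4}$$

Put
$$\beta_s(v)=\frac1s\sum_{d\mid(s,v)}d,\qquad B_s(h)=\sum_\xi\beta_s(v)|\hat h(\xi)|^2=\sum_{d\mid s}\frac ds\|\Pi_dh\|_2^2 .$$
Then $|t_s|\ll\beta_s\ll1$, and
$$B_s(1_\Omega h)\le B_s(h)\quad\text{if $\Omega$ is $H_s$-invariant}.\tag{5}$$
If $\mathcal S$ is a set of such moduli, all of comparable size, then
$$\mathbb E_{s\in\mathcal S}\,\beta_s(v)\ll |\mathcal S|^{-1}\,\#\{d: d\mid v\}\qquad(v\neq0).\tag{6}$$

## 3. Reduction to a finite problem

Say that $\Lambda(\kappa)$ holds if (1) holds at $p=2+\frac4{n-1-\kappa}$ for every $\epsilon$. By [BD3], $\Lambda(0)$ holds. By Hölder's inequality and $\|F\|_\infty\ll N^{O(1)}$, there is a largest $\kappa\in[0,\frac12]$ for which $\Lambda(\kappa)$ holds.

**In Sections 3–5 we fix this $\kappa$ and the corresponding $p$, and assume for contradiction that $\kappa<\kappa_n$.** Note that $\frac12-\frac1p=\frac1{n+1-\kappa}$.

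Fix integers $k\ge2$, $J\ge1$ and reals $\gamma,\sigma>0$ with
$$\kappa+\gamma+\frac nJ\le\frac{n-1}2,\qquad \sigma\le\frac{n-1}2 .\tag{7}$$
Put $j_0=\lfloor J(1+\gamma)/(n-\sigma)\rfloor+1$. By (7), $j_0<J$.

Let $\delta>0$ be small. Estimate (1) fails at the exponent $\tilde p$ given by $\frac12-\frac1{\tilde p}=\frac{1+\delta}{n+1-\kappa}$. By dyadic pigeonholing there are $\epsilon_0>0$, a sequence $\lambda\to\infty$, functions $F$ and heights $\alpha$ such that $E=\{|F|>\alpha\}$ has measure $\mu$ with $\alpha\mu^{1/\tilde p}\ge N^{\epsilon_0}$. Define $R$, $L$ and $f$ by
$$\mu=R^{-(n+1-\kappa)},\qquad L=R^{1/J},\qquad f=1_E\,F/|F| .$$
Since $\alpha^{-\tilde p}\le\mu\le\alpha^{-2}\le N^{-2\epsilon_0}$, the number $R$ lies between two fixed positive powers of $N$.

Write $X\preceq Y$ if $X\le R^{C\delta}Y$ for all large $\lambda$ in the sequence, with $C$ independent of $\delta$. This absorbs constants and factors $N^{o(1)}$. The choice of $E$ and the dual form of $\Lambda(\kappa)$ give
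$$\alpha\mu\succeq \mu^{1/p'}=\mu^{1/2}/R,\qquad\quad \|Ph\|_2\preceq\mu^{1/2}/R\quad\text{whenever }|h|\le1_E .\tag{8}$$

**Proposition 1.** *For large $\lambda$ in the sequence there exist*

- *an integer $1\le j\le j_0$, for which we write $D=L^j$,*
- *a product $r$ of $J+j$ distinct primes in $[L,2L]$ not dividing $2\lambda$,*
- *a number $G$ with $R^{\kappa+\gamma}D^\sigma\le G\le R^{\kappa+\gamma}D^\sigma L^n$,*
- *a set $A\subset\prod_{\ell\mid r}\mathbb F_\ell^n$,*

*with the following properties.*

*(i) For $0\le i\le j$, the number of points of $A$ with prescribed components at $i$ given primes is $O(GL^{-\sigma i})$. For $i=j$ it is also $\preceq R^\kappa$.*

*(ii) If $\mathbf b_\ell$ denotes the component of $\mathbf b$ at $\ell$, then*
$$W(A):=G^{-2k}\sum_{\mathbf b\in A^{2k}}\ \prod_{\ell\mid r}|\mathcal C_\ell(\mathbf b_\ell)|\ \succeq\ \frac{R^{-(2k-2)\kappa}}{rG}.$$

*Proof.* Put $m_s(x)=\#\big(E\cap(x+H_s)\big)$, so that $\int m_s=s^n\mu$.

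We first dispose of very large frequencies. Every coordinate line meets $E$ in $O(N)$ intervals, and $f=1_EF/\max(|F|,\alpha)$. All sets below are defined from polynomially many translates of $E$. So every function $h$ to which we apply Plancherel satisfies $\|h(\cdot+y)-h\|_2^2\le N^{O(1)}|y|$. Hence frequencies beyond a large fixed power of $N$ contribute negligibly. We discard them without further comment. On the remaining frequencies, the right side of (6) is $\preceq|\mathcal S|^{-1}$.

**Step 1: $E$ is sparse in typical cosets.** For $1\le i\le2J$, let $\mathcal S_i$ be the set of products of $i$ distinct primes in $[L,2L]$ not dividing $2\lambda$. Put $S=L^i$, so that $|\mathcal S_i|\succeq S$. Put $S_*=\min(S,R)$ and
$$\Gamma_i=S^{n-1}S_*^{-(n-1-\kappa)}=\begin{cases}S^\kappa,&S\le R,\\ R^\kappa(S/R)^{n-1},&S\ge R.\end{cases}$$
For $R^{-1}\le\theta<1$ let $\Omega_s=\{m_s>\Gamma_i/\theta\}$. We claim that
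$$\mathbb E_{s\in\mathcal S_i}|E\cap\Omega_s|\preceq\theta^{1/(n+1-\kappa)}\mu .\tag{9}$$

Let
$$g=\mathbb E_sT_s(1_{\Omega_s}f)=\mathbb E_s1_{\Omega_s}T_sf.$$
By (6), (8) and $S\le R^2$, we have $\mathbb E_sB_s(f)\preceq\mu/S$. Markov's inequality gives $|\Omega_s|\ll\theta SS_*^{n-1-\kappa}\mu$. Therefore
$$\|g\|_1\le\mathbb E_s|\Omega_s|^{1/2}\|T_sf\|_2\preceq\theta^{1/2}S_*^{(n-1-\kappa)/2}\mu .$$
Cauchy–Schwarz in $s$ at each frequency, followed by (5) and (6), gives
$$\|(I-P)g\|_2^2\preceq S^{-1}\,\mathbb E_sB_s(1_{\Omega_s}f)\preceq\mu/S^2 .$$
By (3) and (8), $\|Pg\|_2^2\preceq\mu/R^2$. So $\|g\|_2\preceq\mu^{1/2}/S_*$. The powers of $S_*$ cancel on interpolating:
$$\|g\|_{p'}\le\|g\|_1^{1-2/p}\|g\|_2^{2/p}\preceq\theta^{1/(n+1-\kappa)}\mu^{1/p'} .$$
Finally,
$$\alpha\,\mathbb E_s|E\cap\Omega_s|\le\langle g,F\rangle\le\|g\|_{p'}\|F\|_p\preceq\|g\|_{p'}.$$
Together with (8) this proves (9).

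**Step 2: choice of the modulus.** Take $\theta=R^{-C\delta}$ with $C$ so large that the left side of (9) is $o(\mu)$. For any $s$ and $a$, the set $\{m_s\le a\}$ is $H_s$-invariant, so $|E\cap\{m_s\le a\}|\le as^{-n}$. Average over $s_0\in\mathcal S_{J+j_0}$ and take a union bound over its divisors. We find one $s_0$ such that at least half of the points $x\in E$ satisfy
$$m_s(x)\preceq\Gamma_i\ \text{ for all }i\text{ and all }s\mid s_0,\ s\in\mathcal S_i,\qquad m_{s_0}(x)\ge\tfrac14s_0^n\mu .\tag{10}$$
By the choice of $j_0$,
$$\tfrac14s_0^n\mu\ge\tfrac14R^{\kappa-1}L^{nj_0}\ge R^{\kappa+\gamma}L^{\sigma j_0}.$$

For each such $x$, let $j\ge0$ be least such that some $r\mid s_0$ with $r\in\mathcal S_{J+j}$ has
$$m_r(x)\ge G_0:=R^{\kappa+\gamma}L^{\sigma j}.$$
Then $j\le j_0$. Since $\Gamma_J=R^\kappa$ and $\delta$ is small, $j\ge1$. Let $G$ be the largest member of $\{G_0,2G_0,4G_0,\dots\}$ not exceeding $\min(m_r(x),L^nG_0)$. By pigeonholing, there is a set $E'\subset E$ with $|E'|\succeq\mu$ on which $j$, $r$ and $G$ are constant.

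For $x\in E'$ let $A_x=(E'-x)\cap H_r$. Minimality of $j$ gives the first bound in (i) for $A_x$ when $1\le i\le j$, and (10) gives the second. Summing over the components at one prime gives $|A_x|\le(2L)^nG_0$. Also $|A_x|\le m_r(x)$. Hence $|A_x|\ll G$, and every $A_x$ satisfies (i).

Let $A$ be the set $A_x$ with the largest $W(A_x)$, and write $W=W(A)$. Put
$$f'=1_{E'}f,\qquad\Omega=E'+H_r,\qquad\omega=r^n\mu/G .$$
Since $m_r\ge G$ on $\Omega$, we have $|\Omega|\le\omega$. By (10), $G\preceq R^\kappa D^{n-1}$, so
$$\omega\succeq D/R.\tag{11}$$

By (7), (10) and the bounds just proved, $E'$ meets each coset of $H_d$ in $\preceq d^{(n-1)/2}$ points for every $d\mid r$. So (4) gives $|\langle T_df',f'\rangle|\preceq\mu/d$. Then (3) gives $\|\Pi_df'\|_2^2\preceq\mu/d$. Consequently
$$B_r(f')\preceq\mu/r .\tag{12}$$

**Step 3: pairing with smaller moduli.** Let $Q=R^{2+C_1\delta}/r$, where $C_1$ is a large constant. For small $\delta$ we have $L\ll Q\le R$. Let $T=\mathbb E_qT_q$, averaged over the primes $q\in[Q,2Q]$ not dividing $2\lambda$. Its multiplier is $1$ when $v=0$, and is $\preceq 1/Q$ otherwise. By (12),
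$$\big|\langle Tf',T_rf'\rangle-\|Pf'\|_2^2\big|\preceq\mu/(Qr).$$
On the other hand, $\|Pf'\|_2\ge\alpha|E'|\succeq\mu^{1/2}/R$. The implied exponents in these two bounds do not depend on $C_1$. Taking $C_1$ large therefore gives
$$\mu/R^2\preceq|\langle Tf',T_rf'\rangle|\le\|Tf'\|_{L^1(\Omega)}^{1-1/k}\,\|Tf'\|_2^{1/k}\,\|T_rf'\|_{2k}.\tag{13}$$
The second inequality is Hölder's, using that $T_rf'$ is supported in $\Omega$.

We estimate the three factors. By (8) and $Q\le R$,
$$\|Tf'\|_2\preceq\mu^{1/2}/Q.$$
Expanding the $2k$-th power on each coset of $H_r$ and using (4),
$$\|T_rf'\|_{2k}\ll r^{-(n+1)/2}G\,(\omega W)^{1/2k}.$$
For the first factor, note that $|T_qf'|\ll Q^{(n-1)/2}\mathrm{Av}_q1_{E'}$ and $\mathrm{Av}_r1_{E'}\ll(\mu/\omega)1_\Omega$. The multiplier of $\mathbb E_q\mathrm{Av}_q$ is $\preceq1/Q$ at $\xi\ne0$. As $\Omega$ is $H_r$-invariant, (11) gives
$$\begin{aligned}\|Tf'\|_{L^1(\Omega)}&\ll Q^{\frac{n-1}2}\frac\mu\omega\,\mathbb E_q\langle\mathrm{Av}_q1_\Omega,1_\Omega\rangle\\&\preceq Q^{\frac{n-1}2}\mu\,(\omega+Q^{-1})\preceq Q^{\frac{n-1}2}\mu\,\omega .\end{aligned}$$

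Insert these bounds in (13) and use $\omega G=r^n\mu$:
$$\frac\mu{R^2}\preceq(Qr)^{\frac{n-1}2}\mu^2\left(\frac{rGW}{(Qr)^{n+1}\mu^2}\right)^{1/2k}\preceq\frac{\mu}{R^2}\,R^\kappa\left(\frac{rGW}{R^{2\kappa}}\right)^{1/2k}.$$
This is (ii). ∎

## 4. Proof of (a) for $n\ge12$

Take $k=\lfloor n/4\rfloor$, $\gamma=1$, $\sigma=2k-1$ and $J\ge n$. Then (7) holds.

Open the sums $K_\ell$ in $\mathcal C_\ell(\mathbf b)$. The average over $u$ of $\psi(c\sum t_i|u-b_i|^2)$ has modulus $\ell^{-n/2}$ if $\sum t_i\ne0$. If $\sum t_i=0$, it vanishes unless $\sum t_ib_i=0$.

Let $\rho$ be the number of indices $i$ for which $b_i$ lies in the affine span of $b_1,\dots,b_{i-1}$. There are $\ell^\rho$ solutions of $\sum t_i=0$, $\sum t_ib_i=0$. Since $n\ge4k$,
$$|\mathcal C_\ell(\mathbf b)|\le\ell^{k-n/2}+\ell^{\rho-k}\le2\ell^{\rho-k}.\tag{14}$$

Fix $b_1,\dots,b_{i-1}\in A$. Let $V_\ell$ be the affine span of their components at $\ell$, so $\dim V_\ell\le2k-2$. Then
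$$\sum_{b\in A}\ \prod_{\ell:\ b_\ell\in V_\ell}\ell\ \le\ \sum_{d\mid r}d\cdot\#\{b\in A:\ b_\ell\in V_\ell\text{ for all }\ell\mid d\}.$$
We bound each term by Proposition 1(i). If $d$ has $m\le j$ prime factors, its term is
$$\ll L^mL^{(2k-2)m}GL^{-\sigma m}=G.$$
If $d$ has more than $j$ prime factors, we use only $j$ of them, and its term is $\preceq rD^{2k-2}R^\kappa\ll G$.

Summing (14) over $b_{2k},\dots,b_1$ in turn now gives $W(A)\preceq r^{-k}$. By Proposition 1(ii) and $r\ge RD$,
$$R^{k-2}\preceq R^{(2k-1)\kappa}D^kL^n,\qquad\text{where }D\le R^{2/(n-2k+1)}L .$$
Let $\lambda\to\infty$, then $\delta\to0$, then $J\to\infty$. We obtain $\kappa\ge\kappa_n$, a contradiction. ∎

## 5. Proof of (a) for $4\le n\le11$

The following estimate replaces (14).

**Proposition 2.** *Let $n\ge4$, let $t\ge1$ be an integer, and let $k=16t$. There is $C_0=C_0(n,t)$ with the following property. For every large prime $\ell$, every $c\in\mathbb F_\ell^\times$, and every measure $\nu$ on $\mathbb F_\ell^n$ of mass at most $1$ with atoms at most $\ell^{-5/4}$,*
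$$\nu^{\otimes 2k}\{\mathbf b:\ |\mathcal C_\ell(\mathbf b)|>C_0\ell^{-3/2}\}\ll_{n,t}\ell^{-t/(2n(n+1))}.$$

Assume this for now. Take
$$\gamma=\tfrac1{10},\qquad\sigma=\tfrac54,\qquad J=100n,\qquad t=6Jn(n+1),\qquad k=16t.$$
For each $\ell\mid r$, push the counting measure of $A$ forward to $\mathbb F_\ell^n$ and divide by a large constant times $G$. By Proposition 1(i), Proposition 2 applies to this measure. Since $|\mathcal C_\ell|\le4^k$ always, and $r\ll R^2$,
$$W(A)\ll r^{-3/2}+L^{-3J}\ll r^{-3/2}.$$
Here $D\le R^{2/5}L$, so Proposition 1(ii) gives
$$R^{2/5}\preceq R^{(2k-1)\kappa}D^{3/4}L^n\le R^{(2k-1)\kappa+3/10}L^{n+1}.$$
Letting $\lambda\to\infty$ and then $\delta\to0$, we find $(2k-1)\kappa\ge\frac1{10}-\frac{n+1}{100n}>0.08$. As $2k=19200\,n^2(n+1)<3\cdot10^7$, this gives $\kappa>10^{-9}$, a contradiction.

It remains to prove Proposition 2.

### 5.1. Cited results

We use the Lang–Weil bound, standard degree and constructibility bounds, and the following facts.

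**(D)** (Deligne [D].) Compactly supported direct images of mixed sheaves are mixed, and irreducible lisse mixed sheaves on a smooth variety are pure. The group $H^i_c$ of a lisse sheaf of weight $0$ has weights at most $i$. In particular, if such a sheaf on a smooth geometrically irreducible $z$-dimensional variety has no geometric coinvariants, its trace sum over $\mathbb F_q$ is $O(q^{z-1/2})$. The constant is uniform in algebraic families.

**(K)** (Katz [K1]; see also [FKM].) For even $n$, the function $-K_q$ on $\mathbb F_q^\times$ is the trace function of a lisse sheaf $\mathcal K$ of rank $2$ and weight $0$ on $\mathbb G_m$. Its geometric monodromy group is $SL_2$, and its inertia at $0$ is nontrivial unipotent. For $a\ne a'$, the joint geometric monodromy group of $[\times a]^*\mathcal K$ and $[\times a']^*\mathcal K$ is $SL_2\times SL_2$.

**(Q)** (Quantitative sheaf theory [SFFK, §§6–7].) The function $\mathcal C_q$ is the trace function of a mixed complex with integer weights on $\mathbb A^{2kn}_{\mathbb F_\ell}$. This complex is a Tate twist of the compactly supported direct image of a Kummer sheaf tensored with an Artin–Schreier sheaf. Its stalks have total dimension at most some $C_0(n,k)$. Every closed subvariety of bounded degree splits into boundedly many smooth connected strata, with closures of bounded degree, on which its cohomology sheaves are lisse. These bounds do not depend on $\ell$ or $c$.

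From now on a *variety* $Z$ is a closed, geometrically irreducible subvariety of $\mathbb A^n$ defined over $\mathbb F_\ell$.

### 5.2. Cancellation on a variety

**Lemma 3.** *Let $\dim Z\ge2$ and $h\ge1$, and let $\ell$ be large in terms of $n$, $h$ and $\deg Z$. For all powers $q$ of $\ell$, and all but $O(q^{hn-4h/3})$ tuples $(u_1,\dots,u_h)\in(\mathbb F_q^n)^h$,*
$$\sum_{b\in Z(\mathbb F_q)}\prod_{i=1}^hK_q(c|u_i-b|^2)\ll q^{\dim Z-1/2}.$$
*The constants do not depend on $q$.*

*Proof.* Let $\Bbbk=\overline{\mathbb F}_\ell$. Let $\phi_u\in\Bbbk(Z)$ be the function $b\mapsto c|u-b|^2$. Let $\bar Z$ be the normalization of the projective closure of $Z$.

Fix non-collinear points $b_0,b_1,b_2\in Z(\Bbbk)$, and put $\pi(u)=(|u-b_i|^2)_{i=0}^2$. Fixing the two differences of the coordinates of $\pi$ confines $u$ to an affine subspace of codimension $2$. Moreover $\pi$ is smooth off the plane through $b_0,b_1,b_2$. This yields two counts.

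**(α)** There are $O(q^{n-2})$ points $u$ with $\phi_u$ constant, and $O(q^{n-2})$ with $\phi_u$ equal to a given function.

**(β)** Consider a set of pairs $(u,u')$ in which each of $\phi_u,\phi_{u'}$ determines the other up to $O(1)$ choices. It has $O(q^{2n-3}+q^4)=O(q^{2n-3})$ elements.

We show that the indices of any tuple without cancellation can be partitioned into blocks of three kinds:

- singletons, with $O(q^{n-2})$ choices;
- pairs, with $O(q^{2n-3})$ choices;
- blocks of size $g\ge3$, with $O(q^{n+(g-1)(n-2)})$ choices.

Each kind saves at least $q^{4/3}$ per index, which proves the lemma.

*Even $n$.* Indices with $\phi_{u_i}$ constant give bounded constant factors, and we take them as singletons. For the other indices put $\mathcal F_i=\phi_{u_i}^*\mathcal K$, on a dense smooth open subset of $Z$. Dominant pullback preserves connected monodromy groups, so each $\mathcal F_i$ has geometric monodromy $SL_2$.

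Group these indices by the geometric isomorphism class of $\mathrm{Sym}^2\mathcal F_i$. Suppose some class has just one index. By the Goursat–Kolchin–Ribet argument [K2, §1.8], the joint monodromy group then contains $SL_2$ in that coordinate alone. So $\bigotimes\mathcal F_i$ has no coinvariants, and (D) gives cancellation.

We may therefore assume that each class has at least two indices. By (α) and (β), it suffices to show that, within a class, $\phi_u$ determines $\phi_{u'}$ up to $O(1)$ choices.

The sheaf $\mathrm{Sym}^2\phi_{u'}^*\mathcal K$ is ramified along every zero divisor of $\phi_{u'}$ in $\bar Z$. So these divisors are zeros or poles of $\phi_u$. All poles lie at infinity, and all multiplicities are bounded. Thus $\phi_{u'}$ has $O(1)$ possible divisors. The divisor determines $\phi_{u'}$ up to a scalar, and the last assertion of (K) leaves at most one scalar.

*Odd $n\ge5$.* Salié's formula says that $K_q(y)=\varepsilon_q\sum_{z^2=y}\psi(2z)$ with $|\varepsilon_q|=1$. So our sum is, up to a unit, the sum of $\psi(2\sum z_i)$ over the cover $z_i^2=\phi_{u_i}$ of $Z$. As $\ell$ is large, (D) gives cancellation unless $\sum\pm\sqrt{\phi_{u_i}}$ is constant for some choice of signs.

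Square roots from distinct square classes are linearly independent over $\Bbbk(Z)$. So in that case the terms from each nontrivial square class sum to zero. Such a class contains at least two indices, and if it contains exactly two, their functions are equal. We take these classes as blocks, and the indices with $\phi_{u_i}$ a square as singletons. By (α) and (β), it remains to show that each square class contains $\phi_u$ for only $O(q^{n-2})$ points $u$.

The conditions that $\phi_u$ or $\phi_u\phi_{u'}$ be a nonzero square are constructible, since the square roots lie in fixed finite-dimensional spaces of sections on $\bar Z$. So it suffices to rule out an irreducible hypersurface $U\subset\mathbb A^n_\Bbbk$ and a function $g\in\Bbbk(Z)^\times$ such that $\phi_u/g$ is a nonzero square for all $u$ in a dense open set $U^0\subset U$.

Suppose they exist. Let $Z^0\subset Z$ be a dense smooth open set on which $g$ is a unit. For $u\in U^0$, every zero $b\in Z^0$ of $\phi_u$ is a multiple zero, so $u-b\perp T_bZ$. Hence for $b\in Z^0$,
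$$\{u\in U^0:|u-b|^2=0\}\subset b+\{y\in(T_bZ)^\perp:|y|^2=0\}.$$
The right side has dimension at most $n-3$, because $\dim(T_bZ)^\perp\le n-2$ and totally isotropic subspaces have dimension at most $n/2<n-2$. The left side, if nonempty, has dimension at least $n-2$. So it is empty.

Thus $|u-b|^2$ is a unit on $U^0\times Z^0$. By Rosenlicht's lemma, it is a function of $u$ times a function of $b$. So the functions $\phi_u$ with $u\in U^0$ are proportional, and $\pi(U)$ lies on a line through the origin. Hence a two-dimensional space of combinations $\sum a_i|u-b_i|^2$ vanishes on $U$.

One nonzero combination has $\sum a_i=0$. It is a nonconstant affine function, so $U$ is a hyperplane. An independent combination is either affine with an independent linear part, or has quadratic part a nonzero multiple of $|u|^2$. Neither can vanish on $U$, a contradiction. ∎

### 5.3. Stratification

Call $\mathbf b\in(\mathbb F_\ell^n)^{2k}$ *bad* if $|\mathcal C_\ell(\mathbf b)|>C_0\ell^{-3/2}$, with $C_0$ as in (Q). Recall that $k=16t$.

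**Lemma 4.** *Let $Z_1,\dots,Z_{2k}$ be varieties of degree at most $\Delta$, at least $k$ of which have dimension at least $2$. Let $\ell$ be large in terms of $n,t,\Delta$. Then the bad points of $X=\prod Z_i$ lie in a closed subset of $X$ of codimension at least $2t$ and degree $O_{n,t,\Delta}(1)$.*

*Proof.* Expand the $6t$-th power of $\mathcal C_q$, sum over $\mathbf b$ first, and apply Lemma 3 with $h=6t$. This gives
$$\sum_{\mathbf b\in X(\mathbb F_q)}|\mathcal C_q(\mathbf b)|^{6t}\ll q^{\dim X}\big(q^{-8t}+q^{-k/2}\big)\ll q^{\dim X-8t}.\tag{15}$$

Stratify $X$ by (Q), and let $Y$ be a stratum containing a bad point. Since $Y$ is smooth, connected and has a rational point, it is geometrically irreducible. On $Y$, write $\mathcal C_q$ as a combination, with nonzero integer coefficients $m_i$, of the trace functions of distinct irreducible lisse sheaves. Each of these is pure of integer weight. Let $w$ be the largest weight. Then $|\mathcal C_\ell|\le C_0\ell^{w/2}$ on $Y(\mathbb F_\ell)$, so $w\ge-2$.

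By the trace formula and (D), for $q=\ell^e$ the quantity
$$q^{-\dim Y-w}\sum_{Y(\mathbb F_q)}|\mathcal C_q|^2$$
equals $o(1)$ plus a fixed linear combination of $e$-th powers of unimodular numbers. By Schur's lemma its mean over $e$ is $\sum m_i^2>0$, the sum being over the constituents of weight $w$. Hölder's inequality now gives, for infinitely many $q$,
$$\sum_{Y(\mathbb F_q)}|\mathcal C_q|^{6t}\gg q^{\dim Y+3tw}\ge q^{\dim Y-6t}.$$
Comparison with (15) yields $\dim Y\le\dim X-2t$. ∎

### 5.4. Proof of Proposition 2

Put $\theta=\ell^{-1/(4n+4)}$. Let $Z_1,\dots,Z_{2k}$ be varieties of degree at most $\Delta$, let $A_i\subset Z_i(\mathbb F_\ell)$, and put
$$a_i=\max\big(\nu(A_i),\,\theta^{\,n-\dim Z_i}\big).$$
We claim that, for $\ell$ large in terms of $n,t,\Delta$,
$$\nu^{\otimes2k}\Big\{\mathbf b\in\prod A_i\ \text{bad}\Big\}\ll_{n,t,\Delta}\theta^{2t/n}\prod a_i .\tag{16}$$
The proposition is the case $Z_i=\mathbb A^n$, $A_i=\mathbb F_\ell^n$. We prove (16) for all $\Delta$ by induction on $\sum\dim Z_i$.

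If $\dim Z_i\le1$, then $\nu(A_i)\ll\ell^{-1/4}=\theta^{n+1}\le\theta a_i$. This proves (16) when more than $k$ of the $Z_i$ have dimension at most $1$, and in particular it starts the induction.

Otherwise let $Y$ be the closed set given by Lemma 4. Choose $b_1,b_2,\dots$ in turn, and follow the codimension of the fibre of $Y$ in the product of the remaining $Z_i$. At step $i$ this codimension can drop only if $b_i$ lies in a proper closed subset of $Z_i$ of bounded degree, determined by the earlier choices. It then drops by at most $n$. So each point of $Y$ has at least $2t/n$ such exceptional steps. The rational points of each exceptional subset are covered by boundedly many varieties $Z'\subsetneq Z_i$ of degree at most some $\Delta'=\Delta'(n,t,\Delta)$.

As long as some variety $Z'\subsetneq Z_i$ of degree at most $\Delta'$ meets what remains of $A_i$ in a set of mass greater than $\theta a_i$, remove that set from $A_i$. Do this for every $i$.

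Each removed piece has mass greater than $\theta^{\,n-\dim Z'}$. So the induction hypothesis, with $Z'$ in place of $Z_i$, gives (16) for that piece with $a_i$ replaced by its mass. The pieces are disjoint, so all tuples with a removed coordinate contribute $O(\theta^{2t/n}\prod a_i)$ in total.

Among the remaining points, an exceptional choice of $b_i$ has mass $O(\theta a_i)$. So these tuples also contribute $O(\theta^{2t/n}\prod a_i)$. This proves (16), and with it Proposition 2 and part (a). ∎

## 6. Proof of (b)

Write $\kappa=\kappa_n$ and $\tau=\tau_n$. Put $a=1$ if $n\ge5$ and $a=2$ if $n=4$. Then
$$\tau=\frac{\kappa}{1+a(1-\kappa)}\le\frac13.$$
In this section $\lesssim$ allows factors $N^{O(\epsilon)}$, and $\|y\|$ is the sup-norm distance from $y$ to $\mathbb Z^n$. For $\alpha\ge1$ put $E=\{|F|>\alpha\}$ and $f=1_EF/|F|$, so that $\alpha|E|\le\|Pf\|_2$.

### 6.1. Preliminaries

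Let $w(\xi)=e^{-\pi|\xi|^2/N^2}$ and $\langle\beta\rangle=(1+4N^4\beta^2)^{1/2}$. Poisson summation gives
$$\sum_\xi w(\xi)c_q(v)e(\beta v+\xi\cdot z)=\sum_{m\in\mathbb Z^n}\Sigma(q,m)\,I(\beta,z-m/q),\tag{17}$$
where
$$\Sigma(q,m)=q^{-n}\sum_{b\bmod q}c_q(|b|^2-\lambda)\,e(m\cdot b/q),$$
$$|I(\beta,y)|=N^n\langle\beta\rangle^{-n/2}e^{-\pi N^2|y|^2/\langle\beta\rangle^2}.$$
The Gauss sum bound gives $\Sigma(q,m)\ll q^{1-n/2}$. Using the Weil–Salié bound on the odd part of $q\le N$, we also get
$$|\Sigma(q,m)|\lesssim q^{-(n-1)/2}(q,\lambda')^{1/2},\qquad\lambda'=2^{\lceil\log_2N\rceil}\lambda .\tag{18}$$

We use the Duke–Friedlander–Iwaniec delta symbol in the form of [MV, Proposition 1.2]. There are functions $p_q(\beta)\ll1$ such that, for all integers $v$ and all $A$,
$$1_{v=0}=\sum_{q\le N}c_q(v)\int_{|\beta|<(qN)^{-1+\epsilon}}p_q(\beta)e(\beta v)\,d\beta+O_{A,\epsilon}(N^{-A}).\tag{19}$$

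The next lemma is a version of a classical lemma of Vinogradov.

**Lemma 5.** *Let $B\ge1$ and $0<\eta\le1/(8B)$. Suppose at least $X/B$ integers $1\le q\le X$ satisfy $\|qy\|\le\eta$. Then $\|dy\|\le16B^2\eta/X$ for some $1\le d\le B$.*

*Proof.* Among these integers and $0$, two differ by some $1\le d\le B$. So $\zeta:=\|dy\|\le2\eta$, and we may assume $\zeta>0$. In the coordinate attaining $\zeta$, the point $qy$ moves in steps of length $\zeta$ as $q$ runs through a residue class modulo $d$. Hence
$$X/B\le d\Big(\frac{X\zeta}d+2\Big)\frac{4\eta}\zeta\le\frac X{2B}+\frac{8B\eta}\zeta .\qquad∎$$

### 6.2. A level set estimate

**Lemma 6.** *If $U\ge1$ and $U^{1+a\tau/2}\le N^{1-\epsilon}$, then*
$$\alpha^2|E|\lesssim UN^{-2}+N^{n-2}U^{-(n-3+\tau)/2}|E| .$$

*Proof.* Multiply (19) by $w(\xi)|\hat f(\xi)|^2$ and sum over $\xi$. The left side becomes $e^{-\pi}\|Pf\|_2^2$.

The part with $q\langle\beta\rangle\le U$ has multiplier
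$$\ll w(\xi)\sum_{q\le U}(q,v)\frac U{qN^2}.$$
This is $\lesssim U/N^2$ for $v\ne0$. For $v=0$ it is $O(U^2/N^2)=o(1)$, which is absorbed on the left. So if $\mathcal H$ is the kernel of the remaining part, then
$$\|Pf\|_2^2\lesssim UN^{-2}|E|+|\langle\mathcal H*f,f\rangle| .\tag{20}$$

Split $\mathcal H$ into dyadic pieces $V/2<q\langle\beta\rangle\le V$ with $U\le V\lesssim N$, and put $\eta=VN^{\epsilon/2-1}$. By (17) and (18), up to a negligible error,
$$|\mathcal H(z)|\lesssim N^{n-2}\sum_VV^{1-n/2}\sum_{q\le V,\ \|qz\|\le\eta}\Big(\frac{(q,\lambda')}q\Big)^{1/2}.$$
Therefore
$$|\mathcal H(z)|\lesssim N^{n-2}\max_{V,X,g}\,V^{1-n/2}X^{-1/2}\,\#\{q\le X:\|qgz\|\le\eta\},\tag{21}$$
where $X\le V$ is dyadic and $g\mid\lambda'$. In particular $|\mathcal H|\lesssim N^{n-2}U^{-(n-3)/2}$ everywhere.

Put
$$B=U^{\tau/2},\qquad B'=B\,(U/V)^{(n-3)/2}(X/V)^{1/2}.$$
If every count in (21) is at most $X/B'$, then
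$$|\mathcal H(z)|\lesssim N^{n-2}U^{-(n-3+\tau)/2}.\tag{22}$$

Otherwise some count exceeds $X/B'$, which forces $B'>1$. For $n\ge5$ we have $B'V\le BU$. For $n=4$ we have $B'V\le B'^2V\le B^2U$. In both cases $B'\eta\le N^{-\epsilon/2}$. Lemma 5 then gives $d\le B$ with $\|dgz\|\lesssim B^2/N$.

Thus (22) holds outside a set of measure $\lesssim B^{2n+1}N^{-n}$. The $L^1$ norm of $\mathcal H$ on that set is
$$\lesssim N^{-2}U^{-(n-3)/2+\tau(2n+1)/2}\le N^{-2}U,$$
because $\tau(2n+1)\le n-1$. Apply Young's inequality to the two parts of $\mathcal H$ in (20). ∎

### 6.3. Conclusion

Suppose $|E|>0$, and put $M=N^2\alpha^2|E|$ and $M_0=N^{2/(2+a\tau)}$. We claim that
$$\alpha^2\lesssim N^{n-2}M^{-(n-3+\tau)/2}.\tag{23}$$
Let $C$ be a large constant.

If $M\le N^{C\epsilon}$, then (23) follows from $\|F\|_\infty^2\lesssim N^{n-2}$.

If $N^{C\epsilon}\le M\le M_0$, apply Lemma 6 with $U=MN^{-C\epsilon}$. The first term on its right side is absorbed on the left, and (23) follows.

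If $M\ge M_0$, part (a) and Chebyshev's inequality give $\alpha^2\lesssim(N^2/M)^{(n-1-\kappa)/2}$. This implies (23), because the definition of $\tau$ says that $M_0^{(2-\kappa-\tau)/2}=N^{1-\kappa}$.

With $p_0=2+\frac4{n-3+\tau}$, inequality (23) reads
$$\alpha^{p_0}|E|\lesssim N^{p_0(n-2)/2-n}.$$
Summing over dyadic $1\le\alpha\lesssim N^{(n-2)/2}$ proves (2) for every $p\ge p_0$. ∎

## 7. Proof of (c)

Let $n\ge5$, and keep the notation of Section 6. We use the classical bound $\#\{\xi:|\xi|^2=m\}\ll(1+m)^{n/2-1}$. Put $X=N^{n-2}/\alpha^2$, so that $X\gg1$ when $E$ is nonempty. We shall prove
$$|E|\ll_\epsilon N^{-n}X^{\frac n{n-2}+\epsilon}\qquad\text{if }X\le N^{1/30}.\tag{24}$$

This implies (c). Indeed, let $p>p_0$, and note that $p_0>\frac{2n}{n-2}$. By (24), the levels with $X\le N^{1/30}$ contribute $O(N^{p(n-2)/2-n})$ to $\int|F|^p$. By (b), the remaining levels contribute $O(N^{p(n-2)/2-n-(p-p_0)/60+\epsilon})$.

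To prove (24), write $1_{v=0}=\int_0^1e(tv)\,dt$ and put $Y=N^{1/10}$. Take as major arcs the points $t=b/q+\beta$ with $(b,q)=1$, $q\le Y$ and $\langle\beta\rangle\le Y$.

For $q\le N$ and $|\beta|\le1/(qN)$, Poisson summation bounds $\sum_\xi w(\xi)e(tv+\xi\cdot z)$ by $O(N^n(q\langle\beta\rangle)^{-n/2})$. By Dirichlet's theorem, the minor arcs therefore contribute a kernel of size $O(N^{n-2}Y^{-1/2})$.

On the major arcs we subtract local means. Define
$$c_q^\flat(\xi)=\prod_{\ell^e\|q}\big(c_{\ell^e}(v)-\Sigma(\ell^e,0)\big).$$
Then $|c_q^\flat|\ll q^\epsilon(q,v)$, and
$$\sum_{q\le Y}c_q(v)=\sum_{q\le Y}\gamma_q\,c_q^\flat(\xi),\qquad\gamma_q=\sum_{s\le Y/q,\ (s,q)=1}\Sigma(s,0)\ll1 .$$
Formula (17) holds for $c_q^\flat$, with the sum restricted to those $m$ for which the reduced denominator of $m/q$ has the same prime factors as $q$. Let $1\le U\le Y$, and split the major arc multiplier into two parts.

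*The part $q\langle\beta\rangle>U$.* Distinct points $m/q$ with $q\le Y$ are $Y^{-2}$-separated. So at a given $z$, at most one of them contributes non-negligibly. Let $q_0$ be its reduced denominator. The kernel at $z$ is then
$$\ll N^{n-2}\sum_{\operatorname{rad}q=\operatorname{rad}q_0}\max(q,U)^{1-n/2}\ll N^{n-2}U^{1-n/2+\epsilon}.$$
Here we used that $\sum_{\operatorname{rad}q=\operatorname{rad}q_0}q^{-\epsilon}=\prod_{\ell\mid q_0}(\ell^\epsilon-1)^{-1}\ll_\epsilon1$.

*The part $q\langle\beta\rangle\le U$.* Its multiplier is $\ll w(\xi)U^{1+2\epsilon}N^{-2}d(v,U)$, where $d(v,U)$ counts the divisors of $v$ up to $U$. Frequencies with $d(v,U)\le U^\epsilon$ therefore contribute $O(U^{1+3\epsilon}N^{-2}|E|)$ to $\|Pf\|_2^2$.

For every integer $A\ge1$ and every $V\ge1$,
$$\sum_{0<|v|\le V}d(v,U)^A\le2V\sum_{d_1,\dots,d_A\le U}\frac1{\operatorname{lcm}(d_1,\dots,d_A)}\ll_AVU .$$
Take $A$ large and count $v=0$ separately. The sum of $w(\xi)$ over the frequencies with $d(v,U)>U^\epsilon$ is then $O(N^{n-2}+N^nU^{-n-3})$. Since $|\hat f|\le|E|$, these frequencies contribute
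$$O\big((N^{n-4}U^3+N^{n-2}U^{-n})|E|^2\big).$$

Combining all the parts,
$$\alpha^2|E|^2\ll U^{1+3\epsilon}N^{-2}|E|+N^{n-2}\big(U^{1-n/2+\epsilon}+N^{-1/20}\big)|E|^2 .$$
For $X\le N^{1/30}$, take $U=C(1+X)^{1/(n/2-1-\epsilon)}$ with $C$ large. Then $U\le Y$ for large $N$, and the last term is absorbed on the left. This proves (24) and completes the proof of the theorem. ∎
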